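\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\hX}{\widehat X}
\newcommand{\bZ}{\overline Z}

\title{Quasi-isometric rigidity of hyperbolic right-angled buildings of large thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
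\maketitle

\begin{abstract}
Let $G$ be a one-ended hyperbolic graph product of finite groups over a graph $\Gamma$. Suppose that the order of each vertex group exceeds one plus the growth rate of the right-angled Coxeter group $W_\Gamma$. We prove that the quasi-isometries of $G$ have uniformly bounded constants, up to finite distance. As a consequence, there is a locally finite graph on which every group quasi-isometric to $G$ acts geometrically, and whose quasi-isometries are all at finite distance from automorphisms. This extends the rigidity found by Bourdon and Pajot for right-angled Fuchsian buildings to sufficiently thick right-angled buildings of every one-ended hyperbolic type, in every dimension. It applies to the right-angled Coxeter groups obtained from any one-ended hyperbolic one by replacing the vertices of its defining graph with large enough cliques. No Loewner property of the boundary is assumed.
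\end{abstract}

\section{Introduction}

The methods used to study quasi-isometries of a right-angled Coxeter group $W_\Gamma$ depend on whether the group contains flats. Levcovitz's hypergraph index \cite{Lev1} records how product subgroups are chained together, and it determines the divergence of the group \cite{Lev2}. It gives no information about hyperbolic groups. For those, JSJ theory leads to classification results when there are splittings over two-ended subgroups \cite{CM} \cite{DT}. One is left with the hyperbolic groups that have no such splitting, and for them the basic problem is to understand the quasi-isometry group; see \cite{Kl}.

We address this problem for graph products of finite groups. Given a finite simplicial graph $\Gamma$ and a finite group $G_s$ for each vertex $s$, the \emph{graph product} $G$ is the quotient of the free product of the $G_s$ in which groups at adjacent vertices commute. It is a uniform lattice in a right-angled building of type $W_\Gamma$. The orders $q_s=|G_s|$ form the \emph{thickness} of the building (a notion unrelated to the thick metric spaces of \cite{Lev1}). If all vertex groups are powers of $\mathbb Z_2$, then $G$ is itself a right-angled Coxeter group. The group $G$ is hyperbolic when $\Gamma$ has no induced $4$--cycle. It is one-ended when $\Gamma$ is connected, is not a clique and has no separating clique.

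When $\Gamma$ is a cycle of length at least five and all $q_s\ge3$, Bourdon and Pajot \cite{BP1} proved that every quasi-isometry of the building is at finite distance from an isometry. Xie \cite{Xie} extended this to Fuchsian buildings with cocompact lattices, and his theorem yields rigidity for the graph products whose buildings can be given a Fuchsian structure \cite{BX} \cite{Sh}. These results depend on a Loewner metric on the boundary. No such metric is known for a general graph $\Gamma$, even a triangle-free one. Clais \cite[Question 1.1]{Cl} asked whether right-angled hyperbolic buildings of higher dimension are rigid.

Our main result holds for every graph $\Gamma$ giving a one-ended hyperbolic group, once the thickness passes an explicit threshold. Write $\gr(W_\Gamma)$ for the exponential growth rate of $W_\Gamma$ in its standard generators. It is at most $|V(\Gamma)|-1$.

\begin{introtheorem}\label{thm_uniform}
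Let $G$ be a one-ended hyperbolic graph product of finite groups over $\Gamma$, and suppose that
\[ q_s-1>\gr(W_\Gamma)\quad\text{for every vertex } s. \]
This holds, for instance, if every $q_s>|V(\Gamma)|$. Then there is a constant $L$ such that every quasi-isometry of $G$ is at finite distance from an $(L,L)$--quasi-isometry.
\end{introtheorem}

The quasi-isometry group is therefore locally compact, and it supplies a single model for the whole quasi-isometry class.

\begin{introtheorem}\label{thm_model}
Let $G$ be as in Theorem \ref{thm_uniform}. Then $G$ acts geometrically on a connected locally finite graph $Y$ with the following properties.
\begin{enumerate}
\item Every quasi-isometry of $Y$ is at finite distance from an automorphism of $Y$.
\item A finitely generated group is quasi-isometric to $G$ if and only if it acts geometrically on $Y$.
\end{enumerate}
In particular, a finitely generated group quasi-isometric to $G$ is measure equivalent to $G$, and its $\ell^2$--Betti numbers are proportional to those of $G$.
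\end{introtheorem}

In this range of thickness the $\ell^2$--Betti numbers of $G$ can be computed from $\Gamma$ and the $q_s$ \cite{DDJO}. Their ratios are thus computable quasi-isometry invariants of these groups.

Let $\Gamma[k]$ be the graph obtained by replacing each vertex of $\Gamma$ with a $k$--clique, and completely joining the cliques that come from adjacent vertices. Then $W_{\Gamma[k]}$ is the graph product over $\Gamma$ of copies of $\mathbb Z_2^k$.

\begin{introcorollary}
If $W_\Gamma$ is one-ended and hyperbolic and $2^k>|V(\Gamma)|$, then the right-angled Coxeter group $W_{\Gamma[k]}$ satisfies the conclusions of Theorems \ref{thm_uniform} and \ref{thm_model}.
\end{introcorollary}

By \cite{JS}, this includes groups of arbitrarily large virtual cohomological dimension.

The proof has three parts. We first construct an algebra of functions of finite $p$--energy on the boundary of $G$, at a critical exponent $p$. Each quasi-isometry $f$ distorts this energy by some finite factor. We then show that the distortion $R$ of $f$ and $f^{-1}$ satisfies
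\[ R\le C R^{\beta},\qquad \beta<1, \]
with $C$ and $\beta$ independent of $f$. This inequality is the main new step. A function whose energy is increased by $f$ produces many bump functions. After transport by $f$, these are nearly invariant under a compact group of automorphisms of the building, so they nearly descend to an apartment, where there is little room for them. The exponent $\beta$ compares the growth of an apartment with the thickness. Finally, we deduce Theorem \ref{thm_uniform} from the bound on $R$. The energy may fail to separate the points of certain limit sets of special subgroups, and these are handled by induction on $\Gamma$.

Several ingredients have close antecedents. The passage from $\ell^p$--gradients to boundary functions is from \cite{BP2}. Energies defined by renormalized limits appear in \cite{Kig} \cite{MS}, and our flows are a form of Weaver's derivations \cite{Wea}. Bourdon and Kleiner introduced the equivalence relations defined by $\ell^p$--cohomology and related invariant equivalence relations to parabolic limit sets in Coxeter groups \cite{BK1} \cite{BK2}. Clais \cite{Cl} used parabolic limit sets and weighted apartments to study moduli of curves for right-angled buildings. Lemma \ref{lem_loewner} is modelled on the Loewner estimates of \cite{HK}.

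We do not give a combinatorial description of $Y$, and we do not know whether the threshold is needed. For cycles, \cite{BP1} gives more on both counts. Some assumption on the thickness is necessary, since Theorem \ref{thm_uniform} fails for polygon reflection groups.

\begin{conjecture}
The conclusion of Theorem \ref{thm_uniform} holds for every one-ended hyperbolic graph product of finite groups of order at least $3$.
\end{conjecture}

Section \ref{sec_background} collects the geometry of graph products that we need. The energy is constructed in section \ref{sec_energy}, and bump functions in section \ref{sec_bumps}. We bound the distortion in section \ref{sec_distortion} and prove Theorems \ref{thm_uniform} and \ref{thm_model} in section \ref{sec_rigidity}.

\section{Background}\label{sec_background}

We fix $G$ as in Theorem \ref{thm_uniform} and put $W=W_\Gamma$ and $\kappa=\min_s q_s-1$. Note that every $q_s\geq 3$. We also fix $\lambda$ with $\gr(W)<\lambda<\kappa$. The letter $C$ denotes constants that depend only on these data and may change from line to line. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. The oscillation of a function $u$ on a set $A$ is $\osc(u,A)=\sup_Au-\inf_Au$.

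\subsection{Walls and sectors}

The facts in this subsection can be found in \cite{Gen}. Let $X$ be the Cayley graph of $G$ with respect to all non-trivial elements of the vertex groups, and let $|x|=d(1,x)$. Two geodesic words for the same element differ by interchanges of adjacent letters that belong to adjacent vertex groups. For $T\subset V(\Gamma)$, the \emph{special subgroup} $G_T$ is generated by the $G_s$ with $s\in T$. It is the graph product over the subgraph induced by $T$.

A set of vertices $S$ is \emph{gated} if each $x\in G$ has a \emph{gate} in $S$, that is, a vertex of $S$ lying on a geodesic from $x$ to each vertex of $S$. Gated sets are convex. The gate map is $1$--Lipschitz, and it maps every convex set that meets $S$ into itself. Cosets of special subgroups are gated.

A \emph{wall} of type $s$ is the set of edges labelled by $G_s$ in a coset $xG_{Star(s)}$, where $Star(s)$ consists of $s$ and its neighbors. This coset is the \emph{carrier} of the wall. Removing the wall leaves $q_s$ gated components, its \emph{sectors}. They are permuted simply transitively by the group $xG_sx^{-1}$ of \emph{rotations} about the wall. A geodesic crosses each wall at most once. If the carrier of one wall meets two sectors of another, the two walls are said to cross, and their types are then adjacent. The number of carriers that meet a ball is bounded in terms of its radius.

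A sector that does not contain $1$ is \emph{outer}. The gates of $1$ in the outer sectors of a wall are pairwise adjacent and have the same length, called the \emph{depth} of the wall and of these sectors.

Let $S$ be an outer sector of type $s$, and let $y$ be the gate of $1$ in $S$. Each $v\in G$ is uniquely a product $bv^\flat$, where $b\in G_s$ and no geodesic word for $v^\flat$ starts with a letter of $G_s$. We define the \emph{fold}
\[ \iota_S:G\to S,\qquad \iota_S(v)=yv^\flat. \]
Here $|yv^\flat|=|y|+|v^\flat|$. The fold collapses the wall of type $s$ at $1$ and maps each of its sectors isomorphically onto $S$.

\subsection{The boundary}

We use standard facts about hyperbolic groups freely \cite{GH}. Let $Z=\partial X$ and $\hX=G\cup Z$. Fix a visual metric $d(z,z')\asymp\theta^{(z|z')}$ on $Z$, with $0<\theta<1$, that is invariant under the automorphisms of $X$ fixing $1$. It is doubling. We write $B_n(z)$ for the open ball $B(z,\theta^n)$. For each $x\in G$ we choose a geodesic ray from $1$ that passes within distance $C$ of $x$, and call its endpoint $z_x$.

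Let $\cG$ be the group of homeomorphisms of $Z$ induced by quasi-isometries of $X$. Two quasi-isometries induce the same homeomorphism exactly when they are at finite distance. A \emph{triple} is a set $t$ of three points of $Z$, and $o(t)\in G$ denotes its coarse center. A quasi-isometric embedding between hyperbolic spaces preserves centers, up to an error that depends only on its constants and on the hyperbolicity constants.

The \emph{limit set} $\Lambda$ of a wall is the limit set of its carrier. It is fixed pointwise by the rotations. The \emph{open sectors} $\partial S\setminus\Lambda$ partition $Z\setminus \Lambda$ into open sets. For a wall $H$, let $\Omega_H$ be the union of its outer open sectors. The fold $\iota_S$ extends continuously to $\hX$ and maps $Z$ onto $\partial S$.

\begin{lemma}\label{lem_alc}
The space $Z$ is connected and locally connected, and no finite set separates it. There is $L_0\geq 1$ such that any two points of an annulus $\{r\le d(z,\cdot)\le 2r\}$ are joined by an arc in $\{r/L_0\le d(z,\cdot)\le 2L_0r\}$.
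\end{lemma}

\begin{proof}
Local connectivity is due to \cite{BM} \cite{Sw}. The other assertions follow if $Z$ has no local cut point; for the last one see the proof of \cite[Corollary 1.2]{Mac}. By \cite{Bow}, it suffices to show that $Z$ is not a circle and that $G$ does not split over a two-ended subgroup.

Take a wall whose type $s$ is not adjacent to all other vertices. Its open sectors are non-empty, and so is its limit set, since $Z$ is connected. So a finite group of order $q_s\geq3$ acts faithfully on $Z$ with a fixed point. Hence $Z$ is not a circle.

Suppose that $G$ acts on a tree with two-ended edge stabilizers, without inversions or a global fixed point. Two vertex groups have disjoint fixed subtrees. Choose an edge between these subtrees, and let $T$ be the set of $s$ such that $G_s$ fixes it. Then $T$ separates $\Gamma$ and $G_T$ is virtually cyclic. As all $q_s\ge3$, the set $T$ is a clique. This contradicts one-endedness.
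\end{proof}

A \emph{parabolic limit set} is the limit set of a coset $xG_T$. There are finitely many $G$--orbits of such sets, and only finitely many of the sets have diameter above a given positive number. A wall \emph{cuts} a set $M\subset Z$ if $M$ meets two of its open sectors. The next lemma is a version of an argument from \cite{BK1}.

\begin{lemma}\label{lem_parabolic}
Let $M\subset Z$ be a closed set with at least two points. If $M$ is invariant under the rotations about every wall that cuts it, then $M$ is a parabolic limit set.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the family of sectors $S$ such that $M$ is contained in $\partial S$ but not in the limit set of the wall of $S$. Any two members of $\mathcal S$ intersect. Let $A$ be the intersection of all of them.

Let $y$ be a vertex on a geodesic between two points of $M$. Every member of $\mathcal S$ comes within distance $C$ of $y$, so boundedly many of them miss $y$. Applying the gate maps to these in turn, we reach a vertex of $A$ at bounded distance from $y$. So $A\ne\emptyset$ and $M\subset\partial A$.

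Fix $x\in A$, and let $T$ be the set of types of the walls at $x$ that cut $M$. Then $xG_Tx^{-1}$ preserves $M$, so $\partial(xG_T)\subset M$. Moreover, at every vertex of $xG_T$ the walls that cut $M$ are exactly those with type in $T$. A wall crossed by a geodesic in $A$ either cuts $M$ or contains $M$ in its limit set. There are finitely many walls of the second kind, and they cross all walls of the first kind. So a geodesic from $x$ in $A$ can be reordered to cross the walls of the first kind first, and it then stays in $xG_T$ except for boundedly many edges. Thus $\partial A\subset\partial(xG_T)$.
\end{proof}

\subsection{The color group}

Let $x=b_1\cdots b_n$ be a geodesic word with $b_i\in G_{s_i}$. The reflections $r_i=s_1\cdots s_i\cdots s_1$ of $W$ are distinct. We say that $r_i$ \emph{occurs in $x$ with color} $b_i$; this does not depend on the word. We also say that the wall crossed at step $i$ \emph{lies over} $r_i$. All walls over a reflection $r$ have the same depth, which we call the depth of $r$, and their outer sectors are pairwise disjoint.

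For each reflection $r$, conjugate to $s$ say, let $C_r$ be a cyclic group acting simply transitively on $G_s\setminus\{1\}$. Let it act on $G$ by changing the color of $r$ wherever $r$ occurs. It maps cosets of vertex groups to cosets of vertex groups, so it acts by automorphisms of $X$. On each outer sector over $r$, an element of $C_r$ agrees with a rotation. So $C_r$ fixes every point of $Z$ outside the sets $\Omega_H$ with $H$ over $r$. The compact abelian groups
\[ K_m=\prod_{\operatorname{depth}(r)>m}C_r,\qquad K=K_0, \]
act continuously on $\hX$. The group $K_m$ fixes the ball of radius $m$ about $1$, and $|Kx|\ge\kappa^{|x|}$. We write $A_m$ for averaging over $K_m$.

\begin{lemma}\label{lem_geometry}
The following hold for all $z\in Z$ and $m,k\ge0$.
\begin{enumerate}
\item The number of walls of depth at most $|x|+D$ that are crossed after $x$ by some geodesic from $1$ through $x$ is bounded in terms of $D$.
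\item $K_mz\subset B_{m-C}(z)$. If $H$ has depth $m$ and $z\in\Omega_H$, then $\Omega_H\subset B_{m-C}(z)$. There are at most $C$ such walls $H$ for given $z$ and $m$.
\item If $m\ge C$, there is an outer sector $S$ of depth at least $m-C$ with $B_m(z)\subset\partial S\subset B_{m-C}(z)$.
\item If $\nu$ is a $K_m$--invariant measure on $Z$, then $\nu(B_{m+k}(z))\lesssim\kappa^{-k}\nu(B_{m-C}(z))$.
\item $B_m(z)$ is covered by at most $C\lambda^k$ sets of the form $K_mB_{m+k}(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x'$ be the first vertex beyond such a wall, and let $y$ be the gate of $1$ in its sector. There is a geodesic from $1$ to $x'$ through $y$, and it lies in the carrier from $y$ on. It fellow travels the given geodesic, so the carrier comes within distance $D+C$ of $x$.

(2) The group $K_m$ fixes the first $m$ steps of a ray from $1$. Every point of $\Omega_H$ is the endpoint of a ray from $1$ through the gate of an outer sector of $H$.

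(3) Let $(x_i)$ be a ray from $1$ to $z$, and consider the walls it crosses between $x_{m-N}$ and $x_m$. By (1), all but boundedly many of them have depth greater than $m-N$ and have carrier farther from $x_m$ than a given constant. The bound is independent of $N$. So such a wall exists for some fixed $N$, and we take its sector containing $x_m$.

(4) Let $(x_i)$ be a ray from $1$ to a point $z'$. By (1), the orbit $K_mx_{m+k}$ has at least $\kappa^{k-C}$ elements. If $gz'\in B_{m+k}(z)$, then $gx_{m+k}$ lies in a fixed ball of radius $C$. So the set of such $g\in K_m$ has Haar measure at most $C\kappa^{-k}$. It is empty unless $z'\in B_{m-C}(z)$. Now integrate over $z'$.

(5) Let $(x_i)$ be a ray from $1$ to a point of $B_m(z)$. There are boundedly many choices for $x_m$. There are at most $C\lambda^k$ choices for the element of $W$ spelled by the types of the next $k+C$ letters. By (1), these data determine the $K_m$--orbit of $x_{m+k+C}$ up to boundedly many possibilities.
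\end{proof}

\section{The critical energy}\label{sec_energy}

In this section we define the energy and prove two lower bounds for it. Let $\ell^r$ denote the space of $r$--summable functions on the oriented edges $e=(e^-,e^+)$ of $X$. For a function $u$ on $G$, put $du(e)=u(e^+)-u(e^-)$.

Let $p$ be the infimum of the $r\ge1$ for which some $K$--invariant $u\in C(\hX)$ is non-constant on $Z$ and has $du\in\ell^r$.

\begin{lemma}\label{lem_exponent}
We have $1<p<\infty$.
\end{lemma}

\begin{proof}
If $u$ is $K$--invariant, then
\begin{equation}\label{eq_decay}
|du(e)|\le\kappa^{-|e^-|/r}\|du\|_r .
\end{equation}
By Lemma \ref{lem_geometry}(5), the interval $u(Z)$ is then covered by $C\lambda^k$ intervals of length $O(\kappa^{-k/r})$. It is a point if $\lambda<\kappa^{1/r}$, so $p\ge\log\kappa/\log\lambda>1$.

An orbit $Kz$ is totally disconnected, so it is a proper closed subset of $Z$. The $K$--average $u$ of $x\mapsto d(z_x,Kz)$ is non-constant on $Z$ and satisfies $|du(e)|\lesssim\theta^{|e^-|}$. So $p<\infty$.
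\end{proof}

Put $P=p+1$ and $p'=p/(p-1)$. For $1<r<p$ and $\varepsilon>0$, let
\[ c_r(\varepsilon)=\inf\bigl\{\|a\|_r:\ u\in C(\hX)\text{ is $K$--invariant},\ \osc(u,Z)\ge1,\ \|du-a\|_P\le\varepsilon\bigr\}. \]

\begin{lemma}\label{lem_constants}
There are $p_k\to p$, with $1<p_k<p$, and $\varepsilon_k\to0$, such that the numbers $c_k=c_{p_k}(\varepsilon_k)$ tend to infinity and satisfy $c_k\le 2c_{p_k}(k\varepsilon_k)$.
\end{lemma}

\begin{proof}
Fix $r<p$. If $c_r(\varepsilon)$ stayed bounded as $\varepsilon\to0$, the corresponding functions would have $du$ bounded in $\ell^P$. By \eqref{eq_decay}, a subsequence would converge uniformly on $\hX$ after subtracting constants. The limit would be non-constant on $Z$ and have $du\in\ell^r$, which is impossible. So $c_r(\varepsilon)\to\infty$.

For $p<s<P$, take an invariant $u$ with $\osc(u,Z)=1$ and $du\in\ell^s$. Put $a=du\cdot 1_{\{|du|>t\}}$. Then $\|a\|_r^r=O(t^{r-s})$ and $\|du-a\|_P^P=O(t^{P-s})$. Hence $c_r(\varepsilon)=O(\varepsilon^{-\gamma})$, where $\gamma\to0$ as $r,s\to p$. Given $k\geq 2$, choose $r=p_k$ and $s$ within $1/k$ of $p$ and with $k^\gamma<2$. Then $c_r(\varepsilon)>2c_r(k\varepsilon)$ cannot hold for all small $\varepsilon$. We take for $\varepsilon_k$ a sufficiently small value at which it fails.
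\end{proof}

Fix a non-principal ultrafilter, along which all limits in $k$ are taken. Consider the ultraproduct of the spaces $\ell^{p_k}$ with the norms $\|\cdot\|_{p_k}/c_k$. For an element $a=(a_k)$, let $\nu_a$ be the weak limit of the measures $c_k^{-p_k}\sum_e|a_k(e)|^{p_k}\delta_{e^-}$ on $\hX$. Let $\cL$ be the closed subspace of those $a$ for which $\nu_a$ is supported on $Z$. It is uniformly convex and uniformly smooth, and in particular reflexive.

A function $\psi\in C(Z)$ acts on $\cL$ by multiplication, through any continuous extension to $\hX$. We have $\|\psi a\|^p=\int|\psi|^p\,d\nu_a$, and this formula extends the action to bounded Borel functions. By partitioning $Z$, we see that if the measures $\nu_{a_i}$ are carried by finitely many Borel sets with overlap at most $N$, then
\begin{equation}\label{eq_overlap}
\Bigl\|\sum a_i\Bigr\|^p\le N^{p-1}\sum\|a_i\|^p .
\end{equation}

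\begin{definition}[Energy]
A pair $(u,a)\in C(Z)\times\cL$ is \emph{admissible} if $a$ has a representative $(a_k)$ for which there are $u_k\in C(\hX)$, converging uniformly to an extension of $u$, with
\[ \sup_k\|du_k-a_k\|_P/\varepsilon_k<\infty. \]
Admissible pairs form a linear space; let $\cD$ be its closure. If $(u,a)\in\cD$, we call $a$ a \emph{gradient} of $u$. Let $\cF$ be the space of functions that have a gradient. For $u\in\cF$, let $\|u\|$ be the least norm of a gradient of $u$. The \emph{energy} of $u$ is $\|u\|^p$. Let $\cN$ be the space of gradients of $0$.
\end{definition}

Since $\cD$ is weakly closed, we have the following fact: if $u_i\to u$ uniformly and the $u_i$ have bounded gradients $a_i$, then every weak limit point of $(a_i)$ is a gradient of $u$. In particular, energy is lower semicontinuous.

\begin{lemma}\label{lem_calculus}
Let $(u,a),(v,b)\in\cD$.
\begin{enumerate}
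\item $(uv,ub+va)\in\cD$, and $(\eta(u),\eta'(u)a)\in\cD$ for $\eta\in C^1(\mathbb R)$.
\item If $\chi$ is bounded, is locally constant on $\{u\ne0\}$ and vanishes elsewhere, then $(\chi u,\chi a)\in\cD$.
\item If $A$ is averaging over a closed subgroup of $K$, then $(Au,Aa)\in\cD$. The measure $\nu_{Aa}$ is invariant under the subgroup and is at most the average of $\nu_a$.
\item For each outer sector $S$, we have $u\circ\iota_S\in\cF$ and $\|u\circ\iota_S\|^p\lesssim\nu_a(\partial S)$.
\item For each $f\in\cG$ there is a bounded operator $f^*$ on $\cL$ with $(u\circ f,f^*a)\in\cD$ and $f^*(\psi a)=(\psi\circ f)f^*a$ for $\psi\in C(Z)$. It is an isometry if $f\in G$.
\item $\osc(A_0u,Z)\le2\|a\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Except in (2), it suffices by continuity to treat admissible pairs.

(1) Apply the product rule, or the mean value theorem, on each edge, and multiply $a_k$ and $b_k$ by the resulting bounded coefficients. For large $k$ and distant edges these coefficients are uniformly close to $u$, $v$ or $\eta'(u)$. Finite sets of edges carry no mass in the limit.

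(2) Let $\eta$ be $C^1$, with $\eta=0$ on $[-t,t]$, $0\le\eta'\le1$, and $\eta'=1$ outside $[-2t,2t]$. Let $(\tilde u,\tilde a)$ be admissible, with $|\tilde u-u|<t/4$. The compact set $\{|\tilde u|\ge t/2\}\subset Z$ splits into finitely many compact pieces on which $\chi$ is constant. Extend these constants to disjoint neighborhoods of the pieces in $\hX$, and by zero elsewhere. For large $k$, the function $\chi\eta(\tilde u_k)$ is continuous, and its differential is $\chi\,d\eta(\tilde u_k)$ outside a fixed finite set of edges. As $c_k\to\infty$, the pair $(\chi\eta(\tilde u),\chi\eta'(\tilde u)\tilde a)$ is admissible. Let $(\tilde u,\tilde a)\to(u,a)$, and then let $t\to0$.

(3) Average $u_k$ and $a_k$, and use Jensen's inequality.

(4) Pull back $u_k$ and $a_k$, putting $0$ on the collapsed edges. Each edge of $S$ has $q_s$ preimages.

(5) Choose a quasi-isometry $\hat f$ inducing $f$. Let $f^*a_k(e)$ be the sum of $a_k$ along a geodesic from $\hat f(e^-)$ to $\hat f(e^+)$. This operator is bounded on all $\ell^r$, uniformly in $r$, and $d(u_k\circ\hat f)=f^*du_k$. The formula for $f^*(\psi a)$ follows as in (1).

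(6) Let $0<t<\osc(A_0u,Z)$. For large $k$, the pair $(A_0u_k/t,A_0a_k/t)$ competes in the definition of $c_{p_k}(k\varepsilon_k)$. So $\|a_k\|_{p_k}\ge tc_k/2$.
\end{proof}

\begin{lemma}\label{lem_nontrivial}
The algebra $\cF$ contains a non-constant function.
\end{lemma}

\begin{proof}
Choose $K$--invariant $u_k$ and $a_k$ with $\|du_k-a_k\|_P\le\varepsilon_k$, $\|a_k\|_{p_k}\le2c_k$ and $u_k(Z)=[0,1]$. This is possible by truncating and averaging.

Let $S$ be an outer sector of depth $n$. It has at least $\kappa^n$ disjoint $K$--translates, so the pullback of $a_k$ by $\iota_S$ has norm at most $C\kappa^{-n/P}c_k$. The function $u_k\circ\iota_S$ is $K$--invariant, and its differential differs from this pullback by at most $C\varepsilon_k$ in $\ell^P$. Since $c_{p_k}(k\varepsilon_k)\ge c_k/2$, we get
\[ \osc(u_k,\partial S)\lesssim\max(\kappa^{-n/P},1/k). \]
By Lemma \ref{lem_geometry}(3), the $u_k$ converge uniformly on $Z$ to a continuous function $u$ of oscillation $1$.

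To obtain convergence on $\hX$, put $\tilde u_k(x)=u_k(z_x)$. Let $\gamma_x$ be a path from $x$ that joins the chosen ray within $C$ steps and follows it to $z_x$. Then $d\tilde u_k=T(du_k)$, where
\[ Tb(e)=b(e)+\sum_{\gamma_{e^+}}b-\sum_{\gamma_{e^-}}b . \]
If the $j$th edge of $\gamma_x$ lies in an orbit $Ke$, then $x$ is within distance $C$ of the orbit of a vertex about $j$ steps before $e$ on a geodesic from $1$. So there are at most $C\kappa^{-j}|Ke|$ such $x$. Summing over $j$, we get $\|Tb\|_r\lesssim\|b\|_r$ for $K$--invariant $b$ and $1\le r\le P$. On each edge $Ta_k$ stays bounded, so $(Ta_k)\in\cL$. Thus $(u,(Ta_k))$ is admissible.
\end{proof}

\begin{lemma}\label{lem_morrey}
Let $(u,a)\in\cD$, with $u$ invariant under $K_m$. If $n\ge m-D$ and $n\geq C$, then
\[ \osc(u,B_n(z))^p\le C_D\,\nu_a(B_{n-C}(z)), \]
where $C_D$ depends only on $G$ and $D$.
\end{lemma}

\begin{proof}
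Take $S$ from Lemma \ref{lem_geometry}(3), with gate $y$, and put $v=u\circ\iota_S$. Changing one color in $x$ changes at most one color in $\iota_S(x)$, and that color comes after $y$. By Lemma \ref{lem_geometry}(1), only boundedly many reflections of depth at most $m$ can occur after $y$. Each of them corresponds to at most two reflections for $x$. So $v$ is invariant under all but boundedly many of the groups $C_r$, and hence under a subgroup of $K$ of index at most some $M=M(D)$.

By Lemma \ref{lem_calculus}(4), it suffices to bound $\osc(v,Z)$ by a multiple of $\|v\|$. Suppose that $\osc(v,Z)=1$, and fix $z_0\in Z$. The set $v(Kz_0)$ has at most $M$ points. As $Z$ is connected, some value $v(z_1)$ is at distance at least $1/(2M)$ from it. Choose a $C^1$ function $\eta\geq0$ that vanishes on $v(Kz_0)$, with $\eta(v(z_1))=1$ and $|\eta'|\le4M$. Then $A_0\eta(v)$ vanishes at $z_0$ and is at least $1/M$ at $z_1$. Lemma \ref{lem_calculus}(6) gives $1/M\le8M\|v\|$.
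\end{proof}

\begin{lemma}\label{lem_loewner}
For every $N$ there is $\delta>0$ with the following property. If $E,F\subset Z$ are continua, and some $u\in\cF$ with $\|u\|\le N$ satisfies $u\le0$ on $E$ and $u\ge1$ on $F$, then
\[ d(E,F)\ge\delta\min(\diam E,\diam F). \]
\end{lemma}

\begin{proof}
Let $a$ be a gradient of $u$ of least norm, and let $z_0\in E$ be closest to $F$. Let $r$ be small, with $d(E,F)<r<\frac14\min(\diam E,\diam F)$, and put
\[ O=\{r/(2L_0)\le d(z_0,\cdot)\le4L_0r\}. \]
We show that $\nu_a(O)\gtrsim1$. This bounds the number of disjoint annuli of this form, which proves the lemma.

The value $A_ju(z)$ is an average of $A_{j+1}u$ over $K_jz$. By Lemmas \ref{lem_geometry}(2), \ref{lem_calculus}(3) and \ref{lem_morrey},
\[ |A_ju(z)-A_{j+1}u(z)|+\osc(A_ju,B_j(z))\lesssim\nu_a(B_{j-C}(z))^{1/p}. \]
Let $n$ be least with $\theta^{n-C}\le r/(10L_0)$. If $d(z_0,z)=t\in[r,2r]$, it follows that
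\[ |u(z)-A_nu(z)|\lesssim\sum_{j\ge n}\nu_a\bigl(\{|d(z_0,\cdot)-t|<\theta^{j-C}\}\bigr)^{1/p}. \]
The mean over $t$ of the $j$th term is at most $C(\theta^{j-n}\nu_a(O))^{1/p}$. So for some $t$ the sum is at most $C\nu_a(O)^{1/p}$. Choose $z\in E$ and $z'\in F$ at distance $t$ from $z_0$. The arc between them given by Lemma \ref{lem_alc} is covered by boundedly many balls of radius $\theta^n$ centered on it. So $|A_nu(z)-A_nu(z')|\lesssim\nu_a(O)^{1/p}$ as well. Since $u(z')-u(z)\ge1$, we get $\nu_a(O)\gtrsim1$.
\end{proof}

\section{Cores and bumps}\label{sec_bumps}

Call two points of $Z$ equivalent if every $u\in\cF$ takes the same value at both. Let $\pi:Z\to\bZ$ be the quotient map. The space $\bZ$ is compact and metrizable, and $\cG$ acts on it. By the Stone--Weierstrass theorem, $\cF$ is dense in $C(\bZ)$. So if two closed subsets of $Z$ have disjoint images in $\bZ$, some function in $\cF$ equals $0$ on one and $1$ on the other.

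\begin{definition}[Core]
A \emph{core} is an equivalence class with more than one point.
\end{definition}

\begin{lemma}\label{lem_cores}
Each core is connected and has the form $\partial(xG_T)$, where $T\ne V(\Gamma)$ and $G_T$ is one-ended. There is $\eta_0>0$ such that distinct cores $c,c'$ satisfy $d(c,c')\ge\eta_0\min(\diam c,\diam c')$.
\end{lemma}

\begin{proof}
Suppose that a core $c$ is covered by two disjoint open sets $O_1,O_2$. Choose $u\in\cF$ equal to $1$ on $c$ and to $0$ outside $O_1\cup O_2$. By Lemma \ref{lem_calculus}(2), $1_{O_1}u\in\cF$. So $c$ lies in one of the two sets.

Suppose that $z,z'\in c$ lie in different open sectors $O,O'$ of a wall, and let $h$ be a rotation about it. For $u\in\cF$, the function $u\circ h-u$ vanishes on the limit set of the wall. So $u+1_{O'}(u\circ h-u)\in\cF$, and evaluating at $z$ and $z'$ gives $u(z)=u(hz')$. Hence $hc=c$, and Lemma \ref{lem_parabolic} applies. We have $T\neq V(\Gamma)$ by Lemma \ref{lem_nontrivial}.

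If $d(c,c')$ is very small compared with both diameters, the two cosets stay within distance $C$ of each other along a long segment. Up to the action of $G$ there are finitely many pairs of cosets within distance $C$. For each pair with disjoint limit sets, the length of such a segment is bounded.
\end{proof}

\begin{lemma}\label{lem_bump}
For $0<\eta<1/4$ there is $C_\eta$ with the following property. Let $r$ be small, and suppose that no core meets both $B(z,2\eta r)$ and $Z\setminus B(z,r)$. Then there is $(\varphi,a)\in\cD$ such that $0\le\varphi\le1$, $\varphi=1$ on $B(z,\eta r)$, $\varphi=0$ outside $B(z,2r)$, $\|a\|\le C_\eta$, and $\nu_a$ is carried by $\{0<\varphi<1\}$.
\end{lemma}

\begin{proof}
Let $g^{-1}$ be the vertex at distance about $\log_\theta r$ from $1$ on a ray to $z$. Then $g$ multiplies distances in $B(z,3r)$ by a factor $\asymp1/r$, and the sets $gB(z,r)$ and $g(Z\setminus B(z,2r))$ are at distance $\gtrsim1$. Put $E=gB(z,\eta r)$ and $F=g(Z\setminus B(z,2r))$. There is $\varepsilon=\varepsilon(\eta)>0$ such that no equivalence class meets the $\varepsilon$--neighborhoods of both $E$ and $F$.

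Fix a finite closed cover of $Z$ of mesh less than $\varepsilon$, and enlarge $E$ and $F$ to the unions of the members that meet them. Only finitely many pairs of sets arise, and the two sets of each pair have disjoint images in $\bZ$. For each pair choose a function in $\cF$ equal to $1$ on the first set and $0$ on the second. Compose it with a $C^1$ map $\mathbb R\to[0,1]$ fixing $0$ and $1$, and pull back by $g$. Lemma \ref{lem_calculus}(1) gives the required gradient.
\end{proof}

We will decompose $Z$ into pieces of a prescribed small mass. Let $\nu\ne0$ be a finite $K_n$--invariant measure on $Z$, and fix $r_0>0$ much smaller than $\theta^n$. For $\tau>0$, put
\[ r_\tau(z)=\sup\{r\le r_0:\nu(B(z,r))\le\tau\}. \]
This function is $1$--Lipschitz and $K_n$--invariant, and it is positive by Lemma \ref{lem_geometry}(4). Let $N_\nu(\tau)$ be the largest number of disjoint balls of the form $B(y,r_\tau(y)/4)$. For a largest such family, each $z\in Z$ is within distance $r_\tau(y)$ of a center $y$ with $r_\tau(y)\asymp r_\tau(z)$.

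A set of positive numbers $\tau$ is \emph{large} if the corresponding set of values of $\log(1/\tau)$ contains a measurable set of lower density at least $3/4$ in $(0,\infty)$. A constant multiple of a large set is large, and two large sets have arbitrarily small common elements.

\begin{lemma}\label{lem_count}
We have $N_\nu(\tau)\lesssim\nu(Z)/\tau$ for a large set of $\tau$.
\end{lemma}

\begin{proof}
In this proof, terms $O(1)$ may depend on $\nu$ and $r_0$. Let $Y_m$ be a maximal $\theta^m$--separated set. If $r_\tau(z)<r_0$, then $\nu(B(z,2r_\tau(z)))>\tau$. By Lemma \ref{lem_geometry}(4), $r_\tau\ge\theta^{CT+O(1)}$ when $\tau\ge e^{-T}$. For such $\tau$, doubling gives
\[ N_\nu(\tau)\le O(1)+C\sum_{0\le m\le CT+O(1)}\#\{y\in Y_m:\nu(B(y,3\theta^m))>\tau\}. \]
The integral over $\tau$ of each term of the sum is at most $C\nu(Z)$. Hence
\[ \int_0^Te^{-t}N_\nu(e^{-t})\,dt\le CT\nu(Z)+O(1), \]
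and the lemma follows from Markov's inequality.
\end{proof}

Let $w\in\cF$ have $\|w\|=1$. Let $a=(a_k)$ be its gradient of least norm, and put $\mu=\nu_a$. The norming functional of $a$ is
\[ \langle J_w,b\rangle=\lim_k c_k^{-p_k}\sum_e|a_k(e)|^{p_k-2}a_k(e)\,b_k(e). \]
It annihilates $\cN$, by minimality. So we may write $J_w(v)$ for its value on any gradient of $v\in\cF$. If $v_i\to v$ uniformly with bounded energy, then $J_w(v_i)\to J_w(v)$. By H\"older's inequality,
\begin{equation}\label{eq_holder}
|\langle J_w,\psi b\rangle|\le\|b\|\,\|\psi\|_{L^{p'}(\mu)},\qquad \langle J_w,\psi a\rangle=\int\psi\,d\mu .
\end{equation}

The next lemma says that a definite part of $\mu$ is carried by bumps of small mass. Its constants do not depend on $w$.

\begin{lemma}\label{lem_many}
For a large set of $\tau$ there are at most $C/\tau$ pairs $(\varphi_i,a_i)\in\cD$ such that:
\begin{enumerate}
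\item $0\le\varphi_i\le1$, $\|a_i\|\le C$, and $\nu_{a_i}$ is carried by $\{\varphi_i>0\}$;
\item the sets $\{\varphi_i>0\}$ have overlap at most $C$, and each has $\mu$--measure at most $C\tau$;
\item $\sum_i\int\varphi_i^2\,d\mu\ge1/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $n$ so that $v=A_nw$ has $J_w(v)\ge1/2$. Let $\nu=\nu_{A_na}$, which has mass at most $1$. Let $\tau$ be a small element of the large set given by Lemma \ref{lem_count}. By Lemma \ref{lem_morrey} there is a constant $C_0\ge100$ such that $\varrho=r_\tau/C_0$ satisfies
\begin{equation}\label{eq_osc}
\osc(v,B(z,10\varrho(z)))\lesssim\tau^{1/p}.
\end{equation}

Put $\eta=\min(\eta_0,1)/10$. Say that $z$ is \emph{near} a core $c$ if $d(z,c)\le2\eta\varrho(z)$ and $\diam c\ge\varrho(z)/2$. By Lemma \ref{lem_cores}, the sets of points near the various cores form a finite disjoint family of closed sets. Among the remaining points, choose a maximal family $z_1,\dots,z_N$ such that the balls $B(z_i,\eta\varrho(z_i)/5)$ are disjoint. By doubling, $N\lesssim N_\nu(\tau)\lesssim1/\tau$, and the balls $B(z_i,2\varrho(z_i))$ have bounded overlap. Lemma \ref{lem_bump} applies at $z_i$ with $r=\varrho(z_i)$, and gives pairs $(\varphi_i,a_i)$. At each point that is near no core, some $\varphi_i$ equals $1$.

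Consider the partition of unity formed by
\[ \psi_i=\varphi_i^2\prod_{j<i}(1-\varphi_j^2)\qquad\text{and}\qquad h=\prod_j(1-\varphi_j^2). \]
If $h(z)\ne0$, then $z$ is near a unique core, and we let $\chi(z)$ be the value of $v$ on that core. Put $\chi=0$ elsewhere. By Lemma \ref{lem_calculus}(2),
\[ v_\tau=\sum_iv(z_i)\psi_i+\chi h\in\cF. \]
By \eqref{eq_osc}, the numbers $v(z_i)$ with $\varphi_i(z)>0$ are within $C\tau^{1/p}$ of $v(z)$, and so is $\chi(z)$ if $h(z)\neq0$. Hence $|v_\tau-v|\lesssim\tau^{1/p}$. The derivatives of the $\psi_j$ and of $h$ with respect to $\varphi_i$ are multiples of $\varphi_i$, and they sum to zero. That of $h$ vanishes at points where $h=0$ and $\varphi_i<1$. It follows that $v_\tau$ has a gradient $\sum_i\chi_i\varphi_ia_i$ with Borel coefficients $|\chi_i|\lesssim\tau^{1/p}$.

By \eqref{eq_overlap}, $\|v_\tau\|\lesssim1$. So $J_w(v_\tau)\ge1/4$ when $\tau$ is small, and \eqref{eq_holder} gives
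\[ 1\lesssim\tau^{1/p}\sum_i\Bigl(\int\varphi_i^{p'}d\mu\Bigr)^{1/p'}. \]
At most $C/(M\tau)$ indices have $\mu(\{\varphi_i>0\})>M\tau$. By H\"older's inequality they contribute at most $CM^{-1/p}$ to the right side. Fix a large constant $M$ and discard these indices. For the others, H\"older's inequality gives $\sum_i\int\varphi_i^{p'}d\mu\gtrsim1$. Since $0\le\varphi_i\le1$ and $\sum_i\mu(\{\varphi_i>0\})\lesssim1$, this implies (3).
\end{proof}

\section{A uniform bound on the distortion of energy}\label{sec_distortion}

This section is devoted to the following theorem.

\begin{theorem}\label{thm_distortion}
There is a constant $C$ such that $\|u\circ f\|\le C\|u\|$ for all $u\in\cF$ and all $f\in\cG$.
\end{theorem}

Let $\cN^\perp\subset\cL^*$ be the annihilator of $\cN$. By the product rule, $\cF\cdot\cN\subset\cN$. So for $J\in\cN^\perp$ and $(u,a)\in\cD$, the formula
\[ \int\psi\,d(Ju)=\langle J,\psi a\rangle\qquad(\psi\in\cF) \]
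defines a signed measure $Ju$ on $\bZ$ that does not depend on $a$. Norms of measures are total variation norms.

\begin{definition}[Flow]
A \emph{flow} is a functional $J\in\cL^*$ for which there is a finite signed measure $\sigma$ on $Z$ with $\langle J,a\rangle=\int u\,d\sigma$ for all $(u,a)\in\cD$.
\end{definition}

\begin{lemma}\label{lem_flow}
Let $J_1\in\cN^\perp$ and $\varepsilon>0$. For all large $n$ there is a flow $J$ with $J=J\circ A_n$ such that $|\langle J-J_1,b\rangle|\le\varepsilon\|b\|$ whenever $b$ is a finite sum of elements $\psi a$, with $\psi\in\cF$ and $a$ a gradient.
\end{lemma}

\begin{proof}
If all flows annihilate $a$, then the annihilator of $\cD$ annihilates $(0,a)$, so $a\in\cN$. By reflexivity, flows are dense in $\cN^\perp$. Choose a flow $J_2$ within $\varepsilon/2$ of $J_1$, with measure $\sigma$.

The functionals $J_2A_n$ are flows. For $m\ge n$ we have $A_mA_n=A_n$. So the norms of the $J_2A_n$ increase to a finite limit, and the midpoint of $J_2A_m$ and $J_2A_n$ has norm at least $\|J_2A_n\|$. As $\cL^*$ is uniformly convex, $J_2A_n$ converges in norm. It remains to show that the limit agrees with $J_2$ on $\psi a$, where $(u,a),(\psi,b)\in\cD$.

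By uniform continuity of $\psi$, we have $\|A_n(\psi a)-\psi A_na\|\to0$. Also $h_n=A_nu-u$ tends to $0$ uniformly, so
\[ \langle J_2,\psi(A_na-a)\rangle=\int\psi h_n\,d\sigma-\langle J_2,h_nb\rangle\longrightarrow0.\qedhere \]
\end{proof}

Let $J=J\circ A_n$ be a flow with measure $\sigma$, and let $A$ be averaging over a closed subgroup of $K_n$. Then $J\circ A=J$ and $A(\psi\,Aa)=A((A\psi)a)$. So
\begin{equation}\label{eq_average}
J(A\varphi)\text{ is the average of the measure }J\varphi\qquad(\varphi\in\cF).
\end{equation}

Let $u\in\cF$ be $K_n$--invariant, with $\|u\|>0$. By \eqref{eq_average} the measure $Ju$ is $K_n$--invariant. Lift its positive and negative parts to $K_n$--invariant measures $\mu^+$ and $\mu^-$ on $Z$. The gradient of $u$ of least norm is fixed by $A_n$. So its measure $\nu$ is $K_n$--invariant, and $\nu(Z)=\|u\|^p$. Define $r_\tau$ from $\nu$, and let $m_\tau(z)$ be the least integer $m$ with $\theta^m\le r_\tau(z)/C_1$. Here $C_1$ is a large constant, fixed in the next proof.

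The following inequality is the key to Theorem \ref{thm_distortion}. Informally, a function that varies slowly along a flow cannot tell apart two small sectors of the same wall, because the flow enters and leaves both of them through that wall.

\begin{lemma}\label{lem_vertical}
In this situation, let $\varphi_i\in\cF$ be finitely many functions with $0\le\varphi_i\le1$ and $\sum_i\varphi_i\le M$. Put $\bar\varphi_i(z)=(A_{m_\tau(z)}\varphi_i)(z)$. Then
\[ \sum_i\int(\varphi_i-\bar\varphi_i)^2\,d\mu^+\lesssim\tau^{1/p}\Bigl(\sum_i\|J\varphi_i\|+M\|\sigma\|\Bigr)+M\|\mu^-\|. \]
\end{lemma}

\begin{proof}
Call a wall $H$ \emph{small} if $\Omega_H$ contains a point $z$ with $m_\tau(z)<\operatorname{depth}(H)$. The set of small walls is $K_n$--invariant. We claim that for every $z'\in Z$,
\begin{equation}\label{eq_small}
\sum_{H\text{ small},\ z'\in\Omega_H}\osc(u,\Omega_H)\lesssim\tau^{1/p}.
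\end{equation}
Let $j_0$ be the least depth in the sum, and let $z$ be a point witnessing that the corresponding wall is small. By Lemmas \ref{lem_geometry} and \ref{lem_morrey} there are boundedly many terms of each depth $j\geq j_0$, and they satisfy
\[ \osc(u,\Omega_H)^p\lesssim\nu(B_{j-C}(z'))\lesssim\kappa^{j_0-j}\nu(B_{j_0-2C}(z')). \]
If $C_1$ is large enough, the last ball lies in $B(z,r_\tau(z))$, which has mass at most $\tau$. This proves \eqref{eq_small}.

List the reflections of depth greater than $n$ as $r_1,r_2,\dots$, in order of depth. Let $E_j$ be averaging over $\prod_{l\ge j}C_{r_l}$. Fix $\varphi=\varphi_i$, and put
\[ g_j=E_{j+1}\varphi-E_j\varphi. \]
The function $g_j$ has mean zero on each $C_{r_j}$--orbit and is invariant under $C_{r_l}$ for $l>j$. So the $g_j$ are orthogonal with respect to every $K_n$--invariant measure. Also, $g_j$ vanishes outside the disjoint open sets $\Omega_H$ with $H$ over $r_j$. Let $\chi_j$ be the indicator function of the union of those $\Omega_H$ for which $H$ is small.

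The function $\varphi-A_m\varphi$ is the uniformly convergent sum of the $g_j$ with $\operatorname{depth}(r_j)>m$. The sets $\{m_\tau=m\}$ are $K_n$--invariant, and on such a set these $g_j$ equal $\chi_jg_j$. Therefore
\begin{equation}\label{eq_orthogonal}
\int(\varphi-\bar\varphi)^2d\mu^+\le\sum_j\int\chi_jg_j^2\,d\mu^+,\qquad
\sum_j\int\chi_jg_j^2\,d\mu^-\le\int\varphi^2\,d\mu^-.
\end{equation}

For each small $H$ over $r_j$, choose a value of $u$ on $\Omega_H$, and let $t_j$ equal this value on $\Omega_H$. By Lemma \ref{lem_calculus}(2), the functions $\chi_jg_j$ and $h_j=\chi_j(u-t_j)g_j$ lie in $\cF$. If $a$ and $b$ are gradients of $u$ and $g_j$, then $\chi_jg_j^2a+2h_jb$ is a gradient of $h_jg_j$. Since $J$ is a flow,
\begin{equation}\label{eq_parts}
\int\chi_jg_j^2\,d(Ju)=\int h_jg_j\,d\sigma-2\int h_j\,d(Jg_j).
\end{equation}

Define a function $\omega_j$ on $\bZ$ as follows. On an equivalence class contained in $\Omega_H$, with $H$ small and over $r_j$, it equals $\osc(u,\Omega_H)$. Elsewhere it is $0$. It is Borel and $K_n$--invariant. We have $|h_j|\le\omega_j\circ\pi$, because classes are connected and $|g_j|\le 1$. By \eqref{eq_small}, $\sum_j\omega_j\lesssim\tau^{1/p}$. By \eqref{eq_average} and the invariance of $\omega_j$,
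\[ \sum_j\Bigl|\int h_j\,d(Jg_j)\Bigr|\le2\sum_j\int\omega_j\,d|J\varphi|\lesssim\tau^{1/p}\|J\varphi\|. \]

Now sum \eqref{eq_parts} over $j$ and $i$. For fixed $j$, the sum over $i$ of the functions $|g_j|$ is at most $2M$. So the terms involving $\sigma$ contribute at most $CM\tau^{1/p}\|\sigma\|$. Together with \eqref{eq_orthogonal}, this gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_distortion}]
Fix $f\in\cG$. Let $R$ be the least number $R\geq 1$ such that both $f$ and $f^{-1}$ multiply energies by at most $R$. It is finite by Lemma \ref{lem_calculus}(5). Put $\beta=\log\lambda/\log\kappa<1$. We will show that
\begin{equation}\label{eq_improve}
\|u\circ f\|^p\lesssim R^\beta\|u\|^p\qquad(u\in\cF),
\end{equation}
with a constant independent of $f$. The same then holds for $f^{-1}$, so $R\lesssim R^\beta$ and hence $R\lesssim1$.

By lower semicontinuity we may replace $u$ by $A_nu$, and so assume that $u$ is $K_n$--invariant for all large $n$. We may also assume that $w=u\circ f$ has $\|w\|=1$. Let $\mu$ and $J_w$ be as in section \ref{sec_bumps}, and let $\mu'$ be the image of $\mu$ under $\pi\circ f$.

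\smallskip
\emph{Step 1: transporting the bumps.} The functional $J_1=J_w\circ f^*$ lies in $\cN^\perp$, and $J_1u=\mu'$ by \eqref{eq_holder}. Let $0<\delta<1$ be a constant depending only on $G$, to be chosen in Step 2. Apply Lemma \ref{lem_flow} with $\varepsilon$ so small that $\varepsilon\|u\|\le\delta$ and $\varepsilon\|(f^{-1})^*\|\le1$. We obtain $n$ and a flow $J=J\circ A_n$ with $\|Ju-\mu'\|\le\delta$. With $\mu^\pm$ and $\nu$ as above, it follows that $\|\mu^-\|\le\delta$ and $\|\pi_*\mu^+-\mu'\|\le\delta$.

There are arbitrarily small $\tau$ for which the conclusion of Lemma \ref{lem_many} holds for $w$, and also
\begin{equation}\label{eq_cells}
N_\nu(\delta\tau)\lesssim\frac{\|u\|^p}{\delta\tau}.
\end{equation}
Take such a $\tau$, with its pairs $(\varphi_i,a_i)$, and put $\phi_i=\varphi_i\circ f^{-1}$. Then $\|\phi_i\|^p\lesssim R$. For some constant $c_0>0$ depending only on $G$,
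\begin{equation}\label{eq_mass}
\sum_i\int\phi_i^2\,d\mu'\ge c_0,\qquad \int\phi_i^2\,d\mu'\lesssim\tau .
\end{equation}

Although the energies of the $\phi_i$ may be large, their variation along $J$ is controlled independently of $f$. Indeed, let $\psi_i\in\cF$ satisfy $|\psi_i|\le1$, and put $b=\sum_i(\psi_i\circ f)a_i$. By \eqref{eq_overlap}, $\|b\|\lesssim\tau^{-1/p}$. Since $f^*(f^{-1})^*b-b\in\cN$,
\[ \sum_i\int\psi_i\,d(J\phi_i)=\langle J,(f^{-1})^*b\rangle\le\langle J_w,b\rangle+\varepsilon\|(f^{-1})^*b\|\le2\|b\|. \]
Hence $\sum_i\|J\phi_i\|\lesssim\tau^{-1/p}$.

\smallskip
\emph{Step 2: many bumps survive averaging.} Put $m(z)=m_{\delta\tau}(z)$ and $\bar\phi_i(z)=(A_{m(z)}\phi_i)(z)$. Take $\tau$ so small that $\tau^{1/p}\|\sigma\|\le1$. Lemma \ref{lem_vertical}, with $\delta\tau$ in place of $\tau$, gives
\[ \sum_i\int(\phi_i-\bar\phi_i)^2d\mu^+\lesssim\delta^{1/p}. \]
Say that an index $i$ \emph{survives} if $\bar\phi_i\ge\delta$ at some point. For every other index,
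\[ \phi_i^2\le2(\phi_i-\bar\phi_i)^2+2\delta^2\,1_{\{\phi_i>0\}}. \]
By bounded overlap, and since $\|\pi_*\mu^+-\mu'\|\le\delta$, these other indices contribute at most $C\delta^{1/p}$ to the sum in \eqref{eq_mass}. We fix $\delta$ so that this is at most $c_0/2$. Then at least $1/(C\tau)$ indices survive.

\smallskip
\emph{Step 3: there is little room for the survivors.} By Lemmas \ref{lem_morrey} and \ref{lem_geometry}(4), for $k\geq C$ and all $m$ and $y$,
\[ \osc(A_m\phi_i,B_{m+k}(y))^p\lesssim\kappa^{-k}\|\phi_i\|^p\lesssim\kappa^{-k}R. \]
Choose $k$ with $\kappa^k\asymp R$ so that these oscillations are at most $\delta/2$. Then $\lambda^k\lesssim R^\beta$.

By Lemma \ref{lem_geometry}(5) and doubling, there is a set of at most $C\lambda^kN_\nu(\delta\tau)$ pairs $(m,y)$ with the following property: each $z\in Z$ lies in $K_mB_{m+k}(y)$ for one of these pairs with $m=m(z)$. So each surviving index $i$ satisfies $A_m\phi_i(y)\ge\delta/2$ for one of the pairs. As $\sum_iA_m\phi_i\le C$, each pair accounts for boundedly many indices. By Step 2 and \eqref{eq_cells},
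\[ \frac1\tau\lesssim\lambda^kN_\nu(\delta\tau)\lesssim\frac{R^\beta\|u\|^p}{\tau}. \]
Since $\|u\circ f\|=1$, this is \eqref{eq_improve}.
\end{proof}

\section{Rigidity}\label{sec_rigidity}

We now pass from energy to geometry. Some care is needed because a core may separate $Z$, and the energy then does not record how the complementary pieces are placed along it.

\begin{definition}[Tame and rigid sets]
A set $\cT$ of triples is \emph{tame} if $\sup_{f\in\cG}\diam o(f\cT)<\infty$. A closed set $M\subset Z$ is \emph{rigid} if every compact set of triples in $M$ is tame.
\end{definition}

Images of tame sets under $\cG$ are tame, and the union of two intersecting tame sets is tame.

\begin{lemma}\label{lem_criterion}
Let $M_1,\dots,M_l$ represent the $G$--orbits in a $\cG$--invariant family of infinite parabolic limit sets, and let $P_i$ be the stabilizer of $M_i$ in $G$. Suppose there are non-empty sets $\cT_i$ of triples in $M_i$ such that:
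\begin{enumerate}
\item[(a)] $\cT_i\cup h\cT_i$ is tame for each $h\in P_i$;
\item[(b)] for all $f\in\cG$ and all $i$, there are $g\in G$ and $j$ with $fM_i=gM_j$ and $f\cT_i\cap g\cT_j\ne\emptyset$.
\end{enumerate}
Then every member of the family is rigid.
\end{lemma}

\begin{proof}
Each $P_i$ is a quasi-convex subgroup with limit set $M_i$. Fix $t_i\in\cT_i$. For $f\in\cG$, define $F:P_i\to G$ by $F(h)=o(fht_i)$. Condition (a), applied to generators of $P_i$, shows that $F$ is Lipschitz with a constant independent of $f$.

Given $h,h'\in P_i$, apply (b) to $fh$ and $fh'$ to obtain $g$ and $g'$. The index $j$ is the same for both, and $g^{-1}g'\in P_j$. By tameness, $F(h)$ and $F(h')$ are uniformly close to $g$ and $g'$. Likewise $o(f^{-1}gt_j)$ and $o(f^{-1}g't_j)$ are uniformly close to $h$ and $h'$. The Lipschitz bound for $f^{-1}g$ now gives $d(h,h')\lesssim d(F(h),F(h'))+1$.

So $F$ is a quasi-isometric embedding with constants independent of $f$. It is at finite distance from the restriction of a quasi-isometry inducing $f$, so its boundary map is $f|_{M_i}$. It therefore sends the center of a triple $t\subset M_i$ uniformly close to $o(ft)$, and $M_i$ is rigid.
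\end{proof}

The space $\bZ$ is a non-degenerate Peano continuum, and we fix a metric on it. The map $\pi$ is closed with connected fibers, so preimages of connected sets are connected. Call a point of $\bZ$ \emph{regular} if it is not the image of a core. We identify regular points with their preimages in $Z$. All but countably many points are regular, and regular points are not cut points of $\bZ$.

We use the following facts about Peano continua \cite[Chapter IV]{Why}. A \emph{true cyclic element} is a maximal non-degenerate connected subset without cut points. It is itself a Peano continuum, and two distinct ones share at most one point. Two points that are not separated by any third point lie in a common true cyclic element. Each component of the complement of a true cyclic element $E$ has a single boundary point, and collapsing each component to that point defines a continuous retraction onto $E$.

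\begin{definition}[Block]
The \emph{block} of a true cyclic element $E$ of $\bZ$ is the closure in $Z$ of the set of regular points of $E$.
\end{definition}

If $M$ is the block of $E$, then $\pi(M)=E$. The group $\cG$ permutes the blocks.

\begin{lemma}\label{lem_blocks}
Every block is a rigid parabolic limit set.
\end{lemma}

\begin{proof}
Let $M$ be the block of $E$, and let $\Lambda$ be the limit set of a wall that cuts $M$. Then $\Lambda$ separates two regular points of $E$. The complement in $E$ of at most one point has connected preimage. So $\pi(\Lambda)$ contains at least two points of $E$. The rotations about the wall fix these points, and hence preserve $E$ and $M$. By Lemma \ref{lem_parabolic}, $M$ is a parabolic limit set.

We claim that a compact set of triples in $M$ is tame if each of its triples has three distinct images in $E$. Let $x_1,x_2,x_3\in E$ be distinct. Any two of them are joined by an arc in $E$ that avoids the third. Choose connected closed neighborhoods $N_i$ of $x_i$ in $E$ that are pairwise disjoint, with each $N_i$ missing the arc between the other two points. Then $\pi^{-1}(N_2\cup N_3)$ lies in a continuum $F_2$ whose image is disjoint from that of $F_1=\pi^{-1}(N_1)$. Some function in $\cF$ equals $0$ on $F_1$ and $1$ on $F_2$. By Theorem \ref{thm_distortion} and Lemma \ref{lem_loewner}, there is $\delta>0$ with
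\[ d(fF_1,fF_2)\ge\delta\min(\diam fF_1,\diam fF_2)\qquad\text{for all }f\in\cG. \]
Let $z_1,z_1'\in F_1$ and $z_i\in\pi^{-1}(N_i)$ for $i=2,3$. Suppose that the centers of $f\{z_1,z_2,z_3\}$ and $f\{z_1',z_2,z_3\}$ are far apart. Compose $f$ with an element of $G$ that moves the midpoint between these centers to $1$. The four image points then form two very close pairs at a definite distance from each other, and each pair has one point in $fF_1$ and one in $fF_2$. This contradicts the inequality. The same argument applies to the other two coordinates, so the triples lying over $N_1\times N_2\times N_3$ form a tame set. The space of three-point subsets of $E$ is connected, since any two of them lie in a finite tree in $E$. The claim follows.

Let $M_1,\dots,M_l$ represent the $G$--orbits of blocks. Let $\cT_i$ consist of the triples in $M_i$ whose images in $\bZ$ are pairwise at distance at least $\varepsilon$, where $\varepsilon>0$ is small. Condition (a) of Lemma \ref{lem_criterion} follows from the claim. To verify (b), choose three disjoint arcs in $\pi(M_i)$, and two disjoint subarcs in each. Lift the twelve endpoints of the subarcs to $M_i$. The triples among these lifts form a tame set. So after composing any given $f\in\cG$ with an element of $G$, we may assume that the images of the twelve points are uniformly separated. Then $fM_i$ belongs to a fixed finite set of blocks, so we may also assume that $fM_i=M_j$ for some $j$.

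For maps $f$ normalized in this way, the image of each of the three arcs has diameter bounded below in $\bZ$. Otherwise there are an arc $I$, with subarcs $I'$ and $I''$, and normalized maps $f_n$ such that $f_nI$ converges to a point. The continua $f_n\pi^{-1}(I')$ and $f_n\pi^{-1}(I'')$ have diameters bounded below, and they lie in shrinking neighborhoods of a single class $c$. So $c$ is a core. Choose $v\in\cF$ equal to $0$ on $\pi^{-1}(I')$ and $1$ on $\pi^{-1}(I'')$. The functions $v\circ f_n^{-1}$ have bounded energy and are constant on $c$. On one of the two continua they differ from that constant by at least $1/2$. This contradicts Lemma \ref{lem_loewner} for large $n$.

We can therefore choose one point in each arc so that the three images under $f$ are uniformly separated in $\bZ$. If $\varepsilon$ is small enough, their lifts to $M_i$ form a triple $t\in\cT_i$ with $ft\in\cT_j$. This proves (b).
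\end{proof}

\begin{lemma}\label{lem_chain}
Any two cores are joined by a finite chain of cores and blocks in which consecutive members share at least three points.
\end{lemma}

\begin{proof}
Let $c\ne c'$ be cores. Each point that separates $\pi(c)$ from $\pi(c')$ is the image of a core. If there were infinitely many such cores, a sequence of them would converge to a point $z\in Z$. A path from $c$ to $c'$ in $Z\setminus\{z\}$ would then miss one of them, which is impossible. So there are finitely many. Together with $\pi(c)$ and $\pi(c')$ they form a chain in which no point separates two consecutive members. Consecutive members thus lie in a common true cyclic element.

It remains to show that $|M\cap c|\ge3$ if $M$ is the block of $E$ and $\pi(c)\in E$. Suppose not. By Lemma \ref{lem_alc} there is a path $\gamma:[0,1]\to Z\setminus(M\cap c)$ that starts at a regular point of $E$ and meets $c$ only at $\gamma(1)$. Compose $\pi\circ\gamma$ with the retraction onto $E$. The resulting path takes the value $\pi(c)$ only at time $1$. So it takes uncountably many values on each interval $[t,1]$, and among them are regular points. The fiber of the retraction over a regular point is that point alone. Hence $\gamma(t)\in M$ for values of $t$ arbitrarily close to $1$. So $\gamma(1)\in M\cap c$, a contradiction.
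\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_uniform}]
We argue by induction on $|V(\Gamma)|$. It suffices to show that $Z$ is rigid. Indeed, for a fixed triple $t$, the maps $g\mapsto o(fgt)$ and $g\mapsto o(f^{-1}gt)$ are then Lipschitz and coarsely inverse to each other, with constants independent of $f\in\cG$. The first of them induces $f$.

If there are no cores, then $Z=\bZ$ is a block, and Lemma \ref{lem_blocks} applies. Suppose there are cores. By Lemma \ref{lem_cores}, each is the limit set of a coset of a one-ended special subgroup $G_T$ with $T\ne V(\Gamma)$. The growth rate of $W_T$ is at most that of $W$, so the theorem holds for $G_T$ by induction. An element of $\cG$ maps cores to cores, and it induces quasi-isometries between the corresponding cosets. There are finitely many sets $T$, so these quasi-isometries can be chosen with uniform constants. Thus every core is rigid.

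The stabilizer of a core acts cocompactly on its triples. So there is a finite union $\cT$ of compact sets of triples, each set lying in one core, such that every triple in a core has a $G$--translate in $\cT$. By Lemmas \ref{lem_blocks} and \ref{lem_chain}, $\cT\cup h\cT$ is tame for every $h\in G$. As $\cG$ permutes the cores, $f\cT$ meets a $G$--translate of $\cT$ for every $f\in\cG$. Lemma \ref{lem_criterion}, applied to the family $\{Z\}$, shows that $Z$ is rigid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_model}]
By Theorem \ref{thm_uniform}, the elements of $\cG$ are uniformly quasi-M\"obius. So $\cG$, with the topology of uniform convergence, is locally compact and acts properly and cocompactly on the space of triples. Let $H$ be a finitely generated group quasi-isometric to $G$. Identifying $\partial H$ with $Z$ gives a homomorphism $H\to\cG$. Since $H$ acts properly and cocompactly on triples, the kernel is finite and the image is a uniform lattice.

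Taking $H=G$, we see that $\cG$ is a non-amenable hyperbolic locally compact group. It acts faithfully on its boundary, so it has no non-trivial compact normal subgroup. Such a group is either a Lie group or totally disconnected \cite[Proposition 5.10]{CCMT}. The images of the groups $K_n$ are non-trivial and shrink to the identity, so $\cG$ is not a Lie group. Being compactly generated and totally disconnected, $\cG$ acts properly and vertex-transitively on a connected locally finite graph $Y$.

Each group $H$ as above acts geometrically on $Y$. The converse in (2) is the \v Svarc--Milnor lemma. A quasi-isometry of $Y$ induces an element of $\cG$ on the boundary and is at finite distance from that element, which proves (1). Finally, lattices in the same locally compact group are measure equivalent, finite kernels do not affect measure equivalence, and measure equivalent groups have proportional $\ell^2$--Betti numbers \cite{Gab}.
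\end{proof}

\end{document}
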